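\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\noindent{\Large\bf Torsion in the fundamental groups of complexified real arrangements}\\

{\small
\begin{quote}
\noindent{\em Abstract.}
We construct an arrangement of 25 lines in the plane, defined over the rational numbers, such that the fundamental group of the complement of its complexification contains an element of order two. This gives a negative answer to the long-standing question of whether arrangement groups are torsion-free. More generally, we show that every finitely generated abelian group embeds in the center of the group of a complexified real line arrangement. The arrangements are built from triples of set partitions, and the proofs involve no computer calculations.
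\end{quote}}

\section{Introduction}
This paper concerns the fundamental group of the complement of a complexified real hyperplane arrangement. The abelianization of such a group is free, and it has long been asked whether the group itself must be torsion-free. We show that torsion of every order occurs, already for lines in the plane.

The examples come from a construction that turns three partitions of a finite set into a line arrangement. The partitions give a presentation of an abelian group, and we find a copy of this group in the center of the fundamental group.

\subsection{Topology}
Let $\cA$ be a finite set of affine hyperplanes in a real vector space $V$. For $H\in\cA$, write $H_0$ for the parallel hyperplane through the origin, and for $d\geq 1$ put
$$M_d(\cA) := V^d\setminus\bigcup_{H\in\cA} H\times H_0^{d-1}.$$
The space $M_1(\cA)$ is the union of the chambers, and its cohomology is the Varchenko--Gelfand ring. The space $M_3(\cA)$ is simply connected. Its cohomology is the associated graded of the Varchenko--Gelfand ring; this was proved over $\Q$ by Moseley \cite{Mos}, and over $\Z$ by Dorpalen-Barry, Proudfoot, and Wang \cite{DPW}.

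Between these two spaces lies $M_2(\cA)$, the complement of the complexified hyperplanes. Its homotopy type is that of the Salvetti complex \cite{Sal,DDP}, and its cohomology is again free abelian \cite{OT}. Unlike its neighbors, it has a complicated fundamental group
$$G(\cA) := \pi_1(M_2(\cA)),$$
which we call the {\bf arrangement group}. Pure braid groups are the best known examples.

The question of whether arrangement groups are torsion-free is one of the basic problems in the subject; see the survey of Falk and Randell \cite{FR}. The answer is yes whenever $M_2(\cA)$ is aspherical, which covers simplicial arrangements \cite{Del} and fiber-type arrangements \cite{FR85}. It is also yes for generic arrangements \cite{Hat}, and for the arrangements whose groups were embedded in products of free groups by Cohen, Falk, and Randell \cite{CFR}. In the other direction, Suciu \cite{Suc} found torsion in the lower central series quotients of certain complex arrangement groups, and Artal Bartolo, Guerville-Ball\'e, and Viu-Sos \cite{AGV} did so for real arrangements. Torsion in a quotient need not lift to the group, however, and as far as we know no arrangement group with a nontrivial element of finite order has appeared before. Our main result is the following.

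\begin{theorem}\label{main}
For every finitely generated abelian group $A$, there is an arrangement $\cA$ of lines in $\R^2$, defined over $\Q$, such that the center of $G(\cA)$ has a subgroup isomorphic to $A$. If $A$ is cyclic of order $n\geq 2$, then $\cA$ may be taken to have $12n+1$ lines.
\end{theorem}

\begin{remark}
Taking $n=2$, we obtain 25 lines whose group has infinite cohomological dimension, is not left-orderable, and is not residually torsion-free nilpotent. Passing to the cone multiplies the group by $\Z$. The same conclusions therefore hold for a central arrangement of 26 planes in $\R^3$, and for the Salvetti complex of its oriented matroid.
\end{remark}

\begin{remark}
The torsion that we construct survives in a nilpotent quotient. Our examples therefore do not decide whether arrangement groups are residually finite or virtually torsion-free. We also do not claim that the number 25 is minimal.
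\end{remark}

\subsection{Combinatorics}
Let $J$ be a finite set, and let $\Pi=(\Pi_1,\Pi_2,\Pi_3)$ be a triple of partitions of $J$. We call $\Pi$ {\bf admissible} if it satisfies the following conditions:
\begin{itemize}
\item[(A1)] Two distinct elements of $J$ share a block in at most one of the three partitions.
\item[(A2)] Every block of $\Pi_1$ has exactly two elements.
\end{itemize}
The {\bf group of} $\Pi$ is the abelian group
$$A(\Pi) := \Z^J\Big/\Big\langle\, \sum_{j\in B} j \;\Big|\; \text{$B$ is a block of $\Pi_1$, $\Pi_2$, or $\Pi_3$}\Big\rangle.$$
For any group $G$, we write $G=\gamma_1G\supset\gamma_2G\supset\cdots$ for the lower central series. Theorem \ref{main} is a consequence of a more precise statement.

\begin{theorem}\label{precise}
Let $\Pi$ be an admissible triple. There is an arrangement of
$$3+7|J|-|\Pi_1|-|\Pi_2|-|\Pi_3|$$
lines in $\R^2$, defined over $\Q$, whose group $G$ admits a homomorphism $\delta:A(\Pi)\to\gamma_3G$ with the following properties:
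\begin{enumerate}
\item The image of $\delta$ is central in $G$.
\item The composition $A(\Pi)\to\gamma_3G/\gamma_4G$ is a split injection.
\end{enumerate}
\end{theorem}

\begin{example}\label{cyclic}
Let $n\geq 2$ and $J=\Z/2n$. Take the blocks of $\Pi_1$ to be the pairs $\{2i,2i+1\}$ and the blocks of $\Pi_2$ to be the pairs $\{2i-1,2i\}$. These two partitions force all of the even elements to have a common class $x\in A(\Pi)$, and all of the odd elements to have class $-x$. If $\Pi_3$ is the partition into even and odd elements, then $\Pi$ is admissible, $A(\Pi)\cong\Z/n$, and the arrangement has $12n+1$ lines. If instead $n=3$ and the blocks of $\Pi_3$ are the pairs $\{i,i+3\}$, then $\Pi$ is admissible and $A(\Pi)\cong\Z$.

A disjoint union of admissible triples is admissible, and its group is the direct sum of their groups. Thus Theorem \ref{precise} implies Theorem \ref{main}.
\end{example}

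\begin{remark}
The arrangement contains three concurrent lines, along with one line $t_j$ for each $j\in J$. The element $\delta(j)$ is the commutator of a meridian of $t_j$ with a commutator $c$ supported at the triple point. Because $c$ can be written using any two of the three concurrent lines, there are three separate ways to produce elements that commute with it, and each of them accounts for one partition. To prove centrality, we write $\delta(j)$ in several ways using different generators. This idea is familiar from the proof that $K_2$ is central in the Steinberg group \cite[\S 5]{Mil}.
\end{remark}

\section{Background on arrangement groups}
In this section we recall a presentation of $G(\cA)$ and a description of $\gamma_3G(\cA)/\gamma_4G(\cA)$. Neither is new. Throughout the paper, our conventions are $g^h:=h^{-1}gh$ and $[g,h]:=g^{-1}g^h$.

\subsection{Randell's presentation}
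Let $\cA$ be an arrangement of lines in $\R^2$, none of them vertical. A {\bf vertex} is a point on at least two lines. The vertices cut the lines into segments and rays, which we call {\bf edges}. The following theorem is due to Randell \cite{Ran}; see also \cite{Sal} and \cite[\S 5.3]{OT}. Some sources write the products in the opposite order, which amounts to inverting all of the generators.

\begin{theorem}\label{randell}
The group $G(\cA)$ has a presentation with one generator for each edge and the following relations at each vertex. List the lines through the vertex in order of increasing slope, and let $a_1,\ldots,a_m$ and $b_1,\ldots,b_m$ be their edges immediately to the left and right of the vertex. Then the product $a_1\cdots a_m$ commutes with each $a_i$, and
$$b_i=(a_1\cdots a_{i-1})\,a_i\,(a_1\cdots a_{i-1})^{-1}\qquad\text{for all $i$.}$$
\end{theorem}

These relations imply that
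$$b_i=(a_{i+1}\cdots a_m)^{-1}a_i\,(a_{i+1}\cdots a_m)\qquad\text{and}\qquad b_m\cdots b_1=a_1\cdots a_m.$$
In particular $b_1=a_1$ and $b_m=a_m$, so the generator attached to a line does not change at a vertex where that line has the smallest or the largest slope.

\subsection{The third nilpotent layer}
Let $L=L_1\oplus L_2\oplus\cdots$ be the free Lie ring on the set $\cA$. Let $I\subset L_2$ be spanned by the brackets $[H,\sum_{H'\ni P}H']$, where $P$ is a vertex and $H$ is a line through $P$. The next lemma appears in work of Porter and Suciu \cite{PS}; we include the short proof.

\begin{lemma}\label{layer}
Let $G=G(\cA)$. There is an isomorphism $\gamma_3G/\gamma_4G\cong L_3/[I,L_1]$ that takes $[[g,g'],g'']$ to $[[H,H'],H'']$ whenever $g,g',g''$ are edges of the lines $H,H',H''$.
\end{lemma}

\begin{proof}
Eliminating the generators $b_i$ from left to right, we may write $G=F/Q$, where $F$ is free on the leftmost edges of the lines. Every edge is represented by a conjugate of the generator of its line, and $Q$ is normally generated by the relators $[a_i,a_1\cdots a_m]$ with $1\leq i<m$, taken over all vertices. We have $\gamma_kF/\gamma_{k+1}F\cong L_k$ by the theorem of Magnus and Witt \cite[Chapter 5]{MKS}. The classes of the relators in $L_2$ span $I$. They are linearly independent, since the bracket of the $i^\text{th}$ and $m^\text{th}$ lines through a vertex occurs in just one of them.

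The abelian group $Q/[Q,F]$ is generated by the relators, so it injects into $L_2$. In other words, $Q\cap\gamma_3F=[Q,F]$. The image of $[Q,F]$ in $L_3$ is $[I,L_1]$, and the lemma follows.
\end{proof}

\begin{corollary}\label{pairing}
Let $A$ be an abelian group, and let $\langle\ ,\ \rangle:(L_2/I)\times L_1\to A$ be a bilinear map such that
\begin{equation}\label{jacobi}
\langle[H,H'],H''\rangle+\langle[H',H''],H\rangle+\langle[H'',H],H'\rangle=0
\end{equation}
for any three distinct lines. Then there is a homomorphism $\omega:\gamma_3G/\gamma_4G\to A$ that takes $[[g,g'],g'']$ to $\langle[H,H'],H''\rangle$ whenever $g,g',g''$ are edges of $H,H',H''$.
\end{corollary}

\begin{proof}
The group $L_3$ is the quotient of $L_2\otimes L_1$ by the Jacobi identity. The left side of \eqref{jacobi} is trilinear and alternating, so it vanishes identically if it vanishes on triples of distinct lines. Now apply Lemma \ref{layer}.
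\end{proof}

\section{The arrangement of an admissible triple}\label{sec:construction}
From now on we fix an admissible triple $\Pi$, along with a linear order on $J$ in which every block of $\Pi_2$ is an interval. In this section we define the arrangement of Theorem \ref{precise}. The main result is Proposition \ref{generic}, which says that it has no incidences other than the intended ones.

\subsection{The lines}
For $a\in\{1,2,3\}$, the {\bf rail} $R_a$ is the line $x=ay$. The three rails meet at the origin $O$. Every other line will be described by an affine function $f(\alpha)=\xi\alpha+\eta$, to which we associate the line $\xi x+\eta y=1$. If $f(a)\neq 0$, this line meets $R_a$ at height $y=1/f(a)$.

Choose a function $f_j(\alpha)=p_j+q_j\alpha$ for each $j\in J$. The arrangement $\cA$ consists of the rails and three further families of lines.
\begin{itemize}
\item For each $j\in J$, the {\bf marker} $t_j$ is the line associated with $f_j$.
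\item For each $j\in J$ and $a\in\{1,2,3\}$, the {\bf level} $v_{j,a}$ is the line associated with the constant function $f_j(a)$. It is the horizontal line through $t_j\cap R_a$.
\item Suppose that $\{a,a',e\}=\{1,2,3\}$ with $a<a'$, and that $j<j'$ are consecutive elements of a block of $\Pi_e$. We include the line associated with
\begin{equation}\label{link}
\frac{(a'-\alpha)f_j(a')+(\alpha-a)f_{j'}(a)}{a'-a},
\end{equation}
and call it a {\bf link of type} $e$. It joins $v_{j,a'}\cap R_a$ to $v_{j',a}\cap R_{a'}$.
\end{itemize}
There are $|J|-|\Pi_e|$ links of type $e$, so the number of lines is as stated in Theorem \ref{precise}. Markers and links will be called {\bf transversals}.

Each marker is required to pass through three points at which a level meets a rail, and each link through two. We call these points {\bf joints}. No joint is assigned to two transversals. Indeed, $v_{j,e}\cap R_e$ is assigned to $t_j$, and we have the following rule for the other two rails.
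\begin{itemize}
\item[(J)] Let $\{a,a',e\}=\{1,2,3\}$. If $v_{j,e}\cap R_a$ is a joint, then it is assigned to a link of type $a'$. This is the link from $j$ to its successor in a block of $\Pi_{a'}$ if $a<e$, and the link from the predecessor of $j$ to $j$ if $a>e$.
\end{itemize}

\subsection{Chains}
Let $\{a,a',e\}=\{1,2,3\}$ with $a<a'$, and let $B=\{j_1<\cdots<j_m\}$ be a block of $\Pi_e$. Write $\ell_i$ for the link of type $e$ between $j_i$ and $j_{i+1}$. The {\bf chain} of $B$ is the sequence
$$(w_0,s_1,w_1,\ldots,s_k,w_k):=(v_{j_1,a},\,t_{j_1},\,v_{j_1,a'},\,\ell_1,\,v_{j_2,a},\,t_{j_2},\,\ldots,\,t_{j_m},\,v_{j_m,a'}),$$
in which levels $w_i$ alternate with transversals $s_i$; see Figure \ref{fig}. We say that this chain has {\bf type} $e$. The following properties are immediate from the construction.
\begin{itemize}
\item[(C1)] The transversal $s_i$ passes through the joints $w_{i-1}\cap R_a$ and $w_i\cap R_{a'}$. The points $w_0\cap R_{a'}$ and $w_k\cap R_a$ are not joints.
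\item[(C2)] The chains of type $e$ are pairwise disjoint. Together they consist of the markers, the links of type $e$, and the levels $v_{j,a}$ and $v_{j,a'}$ for $j\in J$.
\end{itemize}

\begin{figure}[ht]
\centering
\begin{tikzpicture}[xscale=1.4,yscale=.95]
\foreach \x/\n in {0/1,2/2,4/3} \draw[very thick] (\x,1.5) -- (\x,5.6) node[above]{$R_\n$};
\foreach \y/\n in {5/0,4.5/1,3/2,2.5/3} \draw[dashed] (-1,\y) node[left]{$w_\n$} -- (4.6,\y);
\draw[thick] (-.8,5.2) -- (4.8,3.8) node[right]{$s_1=t_{j_1}$};
\draw[thick] (-.4,4.8) -- (3.6,1.8) node[below left]{$s_2=\ell_1$};
\draw[thick] (-.8,3.2) -- (4.8,1.8) node[right]{$s_3=t_{j_2}$};
\foreach \x/\y in {0/5,2/4.5,0/4.5,2/3,0/3,2/2.5} \node at (\x,\y) {$\bullet$};
\end{tikzpicture}
\caption{A schematic picture of a chain of type 3 for a block with two elements. The rails meet at $O$, far below the picture. The joints on $R_1$ and $R_2$ are marked.}
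\label{fig}
\end{figure}

\subsection{Choosing the parameters}
\begin{proposition}\label{generic}
There are rational numbers $p_j,q_j$ for which the lines of $\cA$ are distinct and have the following properties:
\begin{enumerate}
\item Transversals have negative slope. Every transversal and every level meets $R_1,R_2,R_3$ in the open first quadrant, in this order from left to right.
\item Two lines are parallel only if both are levels.
\item The origin and the joints each lie on exactly three lines, and all other vertices lie on exactly two.
\end{enumerate}
\end{proposition}

\begin{proof}
We first treat the $p_j$ and $q_j$ as indeterminates, and show that no unwanted concurrence holds identically. Each of our functions is a sum over $j\in J$ of its {\bf $j$-part}, which is linear in $p_j$ and $q_j$. We say that a function {\bf involves} $j$ if its $j$-part is nonzero. Markers and levels involve one index. Links involve two, and by (A1) no two links involve the same pair.

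Two lines meet on $R_e$ when their functions agree at $\alpha=e$. The levels have distinct values there. A transversal with a joint on $R_e$ has the value of the level through that joint, and distinct transversals use distinct levels. A link of type $e$ has a value that involves both of its indices, and is therefore different from all other values. Thus the only identical concurrences on a rail are the origin and the joints.

Next, suppose that three distinct functions $f,g,h$, not all of them constant, define identically concurrent lines. Then the $2\times 2$ matrix of coefficients of $f-h$ and $g-h$ has determinant zero. Its entries are linear forms, so by unique factorization either its columns or its rows are linearly dependent over $\Q$.
\begin{itemize}
\item {\sf Case 1.} The columns are dependent. Then $f,g,h$ either have the same coefficient of $\alpha$, or have the same value at some $\alpha^*\in\Q$. By the previous paragraph, $\alpha^*\notin\{1,2,3\}$. For a link, this coefficient or value involves both of its indices, so it is shared by no other line. For a marker $t_j$, it is $q_j$ or $f_j(\alpha^*)$, which is also shared by no other line. This is a contradiction.
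\item {\sf Case 2.} The rows are dependent. Then $\kappa f+\kappa'g+\kappa''h=0$ for rational numbers with sum zero, and these numbers are all nonzero because $f,g,h$ are distinct. No index can be involved in just one of the three functions. If none of them is a link, they must therefore be some $f_j$ and two constants, which is impossible.

So suppose that $f$ is a link, involving $j$ and $j'$. We may assume that $g$ involves $j$ but not $j'$, and that $h$ involves $j'$ but not $j$. The $j$-parts of $f$ and $g$ are then proportional. By \eqref{link}, the $j$-part of a link with a joint on $v_{j,a}$ is a nonzero multiple of $(\alpha-a)f_j(a)$. It follows that $g$ is a link with a joint on the same level $v_{j,a}$ as $f$. Applying this reasoning to $j'$ and to the second index of $g$, we find levels $v_{j_1,a_1}$, $v_{j_2,a_2}$, $v_{j_3,a_3}$ with $j_1<j_2<j_3$, any two of which are joined by a link. The definition of a link forces $a_1>a_2>a_3$, so the link between $j_1$ and $j_3$ has type 2. But the blocks of $\Pi_2$ are intervals, so a link of type 2 joins consecutive elements of $J$. This is again a contradiction.
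\end{itemize}

Now consider the nonempty open set of parameters on which $q_j>0$ for all $j$ and $f_j(3)<f_{j'}(1)$ for all $j<j'$. On this set, every transversal has a positive coefficient of $\alpha$. By what we have shown, the set contains a rational point at which the functions are distinct and there are no unwanted concurrences.

Finally, add a large rational constant to every $p_j$. This adds the same constant to all of our functions, and does not affect the concurrences. If the constant is large enough, then every function has a positive constant term, and two functions are proportional only if both are constant. This gives (1) and (2).
\end{proof}

\section{A central subgroup}\label{sec:central}
Fix parameters as in Proposition \ref{generic}, and let $G=G(\cA)$. In this section we construct the homomorphism $\delta$ and prove that its image is central. After setting up notation, we state this as Proposition \ref{central}.

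\subsection{Generators and relations}
At each joint, the transversal has the smallest slope and the rail has the largest. By Theorem \ref{randell}, all edges of a transversal represent the same element of $G$, which we denote by the same symbol as the line. Likewise, all edges of $R_a$ in the first quadrant represent the same element $r_a$. A level $v$ is cut into four pieces by the rails, and these represent elements $v[0],v[1],v[2],v[3]$, from left to right. We call them the {\bf versions} of $v$. The elements just listed generate $G$.

If $v\cap R_a$ is a joint, let $\tau_a(v)\in G$ be the transversal through it, and otherwise let $\tau_a(v):=1$. Theorem \ref{randell} gives the following relations.
\begin{itemize}
\item[(R1)] The element $z:=r_1r_2r_3$ commutes with $r_1$, $r_2$, and $r_3$.
\item[(R2)] Any two transversals commute, and a link of type $e$ commutes with $r_e$.
\item[(R3)] Let $v$ be a level and put $\tau=\tau_a(v)$. Then
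$$v[a]=\tau\, v[a-1]\,\tau^{-1}=v[a-1]^{r_a}.$$
If $u:=\tau\,v[a-1]=v[a]\,\tau$, then $ur_a$ commutes with $r_a$, $\tau$, $v[a-1]$, and $v[a]$. In particular, $r_a$ commutes with $u$, and it acts on $\langle\tau,v[a-1]\rangle=\langle\tau,v[a]\rangle$ in the same way as $u^{-1}$.
\item[(R4)] A transversal with no joint on $v$ commutes with all versions of $v$.
\end{itemize}
To see (R4), note that the transversal commutes with the version that it crosses, and that the versions are conjugate to one another by products of transversals.

Let $\Lambda\subset G$ be the abelian subgroup generated by the markers. For $\la\in\Z^J$, we also write $\la$ for the element $\prod_j t_j^{\la_j}\in\Lambda$. Put
$$c:=[r_1,r_2]\qquad\text{and}\qquad\delta(\la):=[c,\la]=c^{-1}c^\la\in\gamma_3G.$$

\begin{proposition}\label{central}
The map $\delta$ descends to a homomorphism from $A(\Pi)$ to the center of $G$.
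\end{proposition}

\subsection{The centralizer of the triple point}
Let $\Gamma:=\langle r_1,r_2,r_3\rangle$, let $E$ be its commutator subgroup, and let $Z$ be the centralizer of $E$ in $G$. Then $c\in E$, and $\Gamma$ normalizes $Z$. Since $z$ is central in $\Gamma$, we have the following criterion.
\begin{itemize}
\item[(Z)] If $\Gamma=\langle g,h,z\rangle$, then $E\subset\langle g,h\rangle$, so any element that commutes with $g$ and $h$ lies in $Z$. This applies when $g$ and $h$ are any two of $r_1,r_2,r_3$.
\end{itemize}
Let $K_e$ be the normal closure of $r_e$ in $\Gamma$. It contains $E$, and for any $a\neq e$ it is generated by the conjugates of $r_e$ by powers of $r_a$.

\begin{lemma}\label{links}
Let $\ell$ be a link of type $e$. Every $\Gamma$-conjugate of $\ell$ centralizes $K_e$, and therefore lies in $Z$.
\end{lemma}

\begin{proof}
Choose $a$ with $|a-e|=1$. Let $v$ be the level through the joint $\ell\cap R_a$, let $w$ be its version between $R_a$ and $R_e$, and put $\tau=\tau_e(v)$. By (R3) at $v\cap R_e$, the element $w$ normalizes $\langle r_e,\tau\rangle$. By (R2), the link $\ell$ centralizes this subgroup. Hence $r_e$ commutes with the conjugates of $\ell$ by all powers of $w$, and these generate the normal closure of $\ell$ in $\langle\ell,w\rangle$.

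By (R3) at $v\cap R_a$, the element $r_a$ acts on $\langle\ell,w\rangle$ by an inner automorphism, so it preserves this normal closure. Thus $r_e$ commutes with the conjugates of $\ell$ by all powers of $r_a$, which means that $\ell$ centralizes $K_e$. The same is true of its $\Gamma$-conjugates, because $K_e$ is normal in $\Gamma$.
\end{proof}

\begin{lemma}\label{levels}
Every version of every level lies in $Z$.
\end{lemma}

\begin{proof}
The versions of a level are $\Gamma$-conjugate, so it is enough to treat one of them. Let $v=v_{j,e}$, let $a<a'$ be the two indices other than $e$, and put $\ell=\tau_a(v)$ and $\ell'=\tau_{a'}(v)$. By (J) and Lemma \ref{links}, all $\Gamma$-conjugates of $\ell$ centralize $K_{a'}$, all $\Gamma$-conjugates of $\ell'$ centralize $K_a$, and all of these elements lie in $Z$.

If $e\neq 2$, then $a'=a+1$. By (R3), $v[a]\ell$ commutes with $r_a$ and $\ell'v[a]$ commutes with $r_{a'}$. The product $\ell'v[a]\ell$ thus commutes with both $r_a$ and $r_{a'}$. It lies in $Z$ by (Z), and hence so does $v[a]$.

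If $e=2$, then $v[1]\ell$ commutes with $r_1$ and $\ell'v[2]$ commutes with $r_3$. Put $h=r_2r_3r_2^{-1}\in K_3$ and $\ell''=r_2\ell'r_2^{-1}$. Since $r_2v[2]r_2^{-1}=v[1]$, the element $\ell''v[1]$ commutes with $h$. It follows that $\ell''v[1]\ell$ commutes with both $r_1$ and $h$. We have $h=r_1^{-1}zr_2^{-1}$, so (Z) applies, and $v[1]\in Z$.
\end{proof}

Let $N$ be the subgroup generated by the links and by all $\Lambda$-conjugates of all versions of the levels. It is normalized by $\Lambda$.

\begin{lemma}\label{N}
We have $N\subset Z$. Furthermore, for all $\la\in\Lambda$ and all $a$, the conjugates of $\la$ by $r_a$ and by $r_a^{-1}$ lie in $N\la$.
\end{lemma}

\begin{proof}
Let $v=v_{j,a}$ and $F=\langle t_j,v[a]\rangle$. The subgroup $F\cap Z$ contains $v[a]$ by Lemma \ref{levels}. It is normalized by $r_a$, hence by $v[a]t_j$, and hence by $t_j$. So all conjugates of $v[a]$ by powers of $t_j$ lie in $Z$. The other markers commute with $v[a]$ by (R4), so all $\Lambda$-conjugates of $v[a]$ lie in $Z$. The other versions of $v$ are obtained from $v[a]$ by conjugating by $t_j^{\pm1}$ and by links or their inverses. Links lie in $Z$ and commute with $\Lambda$, which proves the first statement.

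The conjugates of $t_j$ by $r_a^{\pm1}$ are conjugate to $t_j$ within $F$. Since $F\subset N\Lambda$ and $N\Lambda/N$ is abelian, they lie in $Nt_j$. The second statement follows.
\end{proof}

\subsection{The relation imposed by a chain}
\begin{lemma}\label{chain}
Let $(w_0,s_1,\ldots,s_k,w_k)$ be a chain of type $e$, and let $a<a'$ be the other two indices. We can choose a version of each level $w_i$, denoted by the same symbol, in such a way that
\begin{itemize}
\item the elements $w_0s_1,\ w_1s_2,\ \ldots,\ w_{k-1}s_k,\ w_k$ commute with $r_a$;
\item the elements $w_0,\ s_1w_1,\ \ldots,\ s_kw_k$ commute with $r_{a'}$.
\end{itemize}
\end{lemma}

\begin{proof}
By (C1), we need to find, for each level $v$ in the chain, a version $w$ such that $w\tau_a(v)$ commutes with $r_a$ and $\tau_{a'}(v)w$ commutes with $r_{a'}$. If $e\neq 2$, then $w=v[a]$ works by (R3).

Suppose that $e=2$, and write $\tau_i=\tau_i(v)$. We know that $v[1]\tau_1$ commutes with $r_1$ and that $\tau_3v[2]$ commutes with $r_3$. If $v=v_{j,1}$, then $\tau_2$ commutes with $r_3$ by (J) and (R2). In this case we take $w=v[1]$, since $\tau_3v[1]=\tau_2^{-1}(\tau_3v[2])\tau_2$. If $v=v_{j,3}$, then $\tau_2$ commutes with $r_1$. In this case we take $w=v[2]$, since $v[2]\tau_1=\tau_2(v[1]\tau_1)\tau_2^{-1}$.
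\end{proof}

\begin{corollary}\label{blocks}
Let $B=\{j_1<\cdots<j_m\}$ be a block of $\Pi_e$, and let $a<a'$ be the other two indices.
\begin{enumerate}
\item The product $t_{j_1}\cdots t_{j_m}$ lies in $Z$.
\item Let $x=[r_a,r_{a'}]$, and let $\la=t_{j_1}\cdots t_{j_i}$ for some $1\leq i\leq m$. Then $x^{-1}x^\la$ commutes with $r_e$.
\end{enumerate}
\end{corollary}

\begin{proof}
Choose versions as in Lemma \ref{chain}. The product $w_0s_1w_1\cdots s_kw_k$ commutes with both $r_a$ and $r_{a'}$, so it lies in $Z$. It also lies in the coset $Nt_{j_1}\cdots t_{j_m}$. Part (1) now follows from Lemma \ref{N}, and it implies part (2) when $i=m$.

Suppose that $i<m$. Put $g=w_0s_1\cdots s_{2i-1}w_{2i-1}\in N\la$, and let $\ell=s_{2i}$ be the next link in the chain. Then $g$ commutes with $r_{a'}$ and $g\ell$ commutes with $r_a$. Since $N$ centralizes $x$, we have
$$x^\la=x^g=[\ell r_a\ell^{-1},\,r_{a'}].$$
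This shows that $x^{-1}x^\la$ lies in the normal closure of $\ell$ in $\langle\Gamma,\ell\rangle$, which is generated by the $\Gamma$-conjugates of $\ell$. These commute with $r_e$ by Lemma \ref{links}.
\end{proof}

\subsection{Proof of Proposition \ref{central}}
\begin{proof}[Proof of Proposition \ref{central}]
By Corollary \ref{blocks}(1), the element $c^\la$ depends only on the class of $\la$ in $A(\Pi)$. The same is therefore true of $\delta(\la)$.

We next show that every marker commutes with $\delta(j)=[c,t_j]$ for every $j\in J$. For a block $B$ of $\Pi_3$, let $G_B$ be the subgroup generated by the transversals in the chain of $B$ and by the versions $v[1]$ of the levels in that chain. By (C1) and (R3), both $r_1$ and $r_2$ normalize $G_B$, and hence so does $c$. Thus $[c,t_j^{\pm1}]\in G_B$ for all $j\in B$. On the other hand, if $i\notin B$, then $t_i$ centralizes $G_B$ by (R2) and (R4).

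Given $j$, let $\{j,j'\}$ be the block of $\Pi_1$ that contains it. Then $j=-j'$ in $A(\Pi)$, so
$$\delta(j)=[c,t_j]=[c,t_{j'}^{-1}].$$
By (A1), $j$ and $j'$ lie in different blocks $B$ and $B'$ of $\Pi_3$, and we conclude that $\delta(j)\in G_B\cap G_{B'}$. Any $i\in J$ lies outside of at least one of these two blocks, so $t_i$ commutes with $\delta(j)$.

For $\la,\mu\in\Z^J$, we have the identity $\delta(\la+\mu)=\delta(\mu)\,\delta(\la)^\mu$. By induction on the length of $\la$ as a word in the markers, $\delta(\la)$ lies in the subgroup generated by the elements $\delta(j)$, and so is centralized by $\Lambda$. The identity now says that $\delta$ is a homomorphism. Let $D$ be its image. Since $N\subset Z$ is normalized by $\Lambda$, it centralizes $c^\la$ for every $\la$, and hence it centralizes $D$.

It remains to prove that $r_1,r_2,r_3$ centralize $D$. For each $e$, the elements $\la$ in Corollary \ref{blocks}(2) generate $\Lambda$ as $B$ ranges over $\Pi_e$. It is therefore enough to show that $r_e$ commutes with $\delta(\la)$ for these $\la$. When $e=3$, this is exactly what the corollary says. For the other two cases, we substitute $r_3=r_2^{-1}r_1^{-1}z$ to obtain
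$$[r_2,r_3]=c^{\,r_1^{-1}}\qquad\text{and}\qquad[r_1,r_3]=(c^{-1})^{r_3}.$$
By Lemma \ref{N}, we have $(c^{\,r})^\la=(c^\la)^{r}$ whenever $r$ is one of the $r_a^{\pm1}$. When $e=1$, the element $x^{-1}x^\la$ of the corollary is thus $\delta(\la)^{r_1^{-1}}$, and so $r_1$ commutes with $\delta(\la)$. When $e=2$, it is
$$\big(c\,\delta(\la)^{-1}c^{-1}\big)^{r_3}.$$
We already know that $\langle r_1,r_3\rangle$ centralizes $D$, and this subgroup contains $c$ by (Z). So the displayed element is $\delta(\la)^{-1}$, and $r_2$ commutes with $\delta(\la)$.
\end{proof}

\section{Proof of Theorem \ref{precise}}
Let $A=A(\Pi)$. Proposition \ref{central} provides the homomorphism $\delta$ and proves part (1) of the theorem. For part (2), we will use Corollary \ref{pairing} to construct a left inverse.

By Proposition \ref{generic}, the group $L_2/I$ is free on the following elements:
\begin{itemize}
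\item $\eps_O:=[R_1,R_2]=[R_2,R_3]=[R_3,R_1]$;
\item $\eps_P:=[R_a,t]=[t,v]=[v,R_a]$, for each joint $P$ with rail $R_a$, transversal $t$, and level $v$;
\item one bracket $[v,v']$ for each unordered pair of distinct levels.
\end{itemize}
The bracket of two lines that meet at any other vertex is zero.

For a transversal $t$, let $\bar t\in A$ be the class of $j$ if $t=t_j$, and zero if $t$ is a link. For $a<a'$, define the sign $\sigma_{aa'}$ by $[R_a,R_{a'}]=\sigma_{aa'}\eps_O$, and let $e$ be the third index. If $(w_0,s_1,\ldots,s_k,w_k)$ is a chain of type $e$, we put
$$y_{aa'}(w_i)=y_{a'a}(w_i):=-\sigma_{aa'}(\bar s_1+\cdots+\bar s_i)\in A.$$
For the levels that lie in no chain of type $e$, we put $y_{aa'}(v)=y_{a'a}(v):=0$. Finally, we put $y_{aa}(v):=0$ for all $a$ and $v$.

\begin{lemma}\label{flow}
Let $\{a,a',e\}=\{1,2,3\}$, and let $v$ be a level.
\begin{enumerate}
\item We have $y_{aa'}(v)=0$ unless both $v\cap R_a$ and $v\cap R_{a'}$ are joints.
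\item If $v\cap R_a$ is a joint of a link of type $a'$, then $y_{aa'}(v)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (C1), part (1) concerns only the first and last levels of a chain. For the first level the sum is empty, and for the last it is one of the defining relations of $A$. In part (2), we have $v=v_{j,e}$ for some $j$, and this level lies in no chain of type $e$ by (C2).
\end{proof}

\begin{proposition}\label{exists}
There is a bilinear map $(L_2/I)\times L_1\to A$ that satisfies \eqref{jacobi} and has $\langle\eps_O,t\rangle=\bar t$ for every transversal $t$.
\end{proposition}

\begin{proof}
We define the pairing on basis elements. Let $\langle\eps_O,t\rangle:=\bar t$ for transversals, and let $\eps_O$ pair to zero with rails and levels. For a joint $P$ with rail $R_a$, transversal $t$, and level $v$, let
$$\langle\eps_P,t'\rangle:=0,\qquad\langle\eps_P,R_{a'}\rangle:=y_{aa'}(v),\qquad\langle\eps_P,v'\rangle:=-\langle[t,v'],R_a\rangle$$
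for every transversal $t'$, rail $R_{a'}$, and level $v'$. The third formula makes sense because $[t,v']$ is either zero or $\eps_{P'}$ for a joint $P'$, so that its right side is given by the second formula.

If $v$ and $v'$ are distinct levels and $H$ is not a level, we use equation \eqref{jacobi} for the triple $v,v',H$ as the definition of $\langle[v,v'],H\rangle$. We let $[v,v']$ pair to zero with all levels. Then \eqref{jacobi} holds for every triple with at least two levels. There are five other kinds of triples.
\begin{itemize}
\item {\sf Case 1.} At least two of the lines are transversals. All three terms vanish, since the bracket of two transversals is zero and each $\eps_P$ pairs to zero with transversals.
\item {\sf Case 2.} The lines are the three rails. Again all three terms vanish.
\item {\sf Case 3.} The lines are $R_a,R_{a'},v$. The left side of \eqref{jacobi} is
$$\langle[R_{a'},v],R_a\rangle+\langle[v,R_a],R_{a'}\rangle.$$
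If both $v\cap R_a$ and $v\cap R_{a'}$ are joints, this equals $-y_{a'a}(v)+y_{aa'}(v)=0$. Otherwise, both terms vanish by Lemma \ref{flow}(1).
\item {\sf Case 4.} The lines are $R_a,R_{a'},t$, with $a<a'$. Let $e$ be the third index. If $t=s_i$ belongs to a chain of type $e$, then the left side of \eqref{jacobi} is
$$\sigma_{aa'}\bar s_i+y_{aa'}(w_i)-y_{aa'}(w_{i-1})=0.$$
Otherwise $t$ is a link of type $a$ or $a'$. Then $\bar t=0$, one of the brackets $[R_{a'},t]$ and $[t,R_a]$ is zero, and the remaining term vanishes by Lemma \ref{flow}(2).
\item {\sf Case 5.} The lines are $R_a,t,v$. The left side of \eqref{jacobi} is
$$\langle[R_a,t],v\rangle+\langle[t,v],R_a\rangle.$$
If $t\cap R_a$ is a joint, this is zero by definition. If not, then $t$ is a link of type $a$ and $[R_a,t]=0$. The second term then vanishes as well, either because $[t,v]=0$ or by Lemma \ref{flow}(2).
\end{itemize}
This accounts for all triples.
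\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $\cA$ be the arrangement of Proposition \ref{generic}. By Proposition \ref{central}, $\delta$ is a homomorphism from $A$ to $\gamma_3G$ with central image. Proposition \ref{exists} and Corollary \ref{pairing} give a homomorphism $\omega:\gamma_3G/\gamma_4G\to A$ with
$$\omega(\delta(j))=\omega\big([[r_1,r_2],t_j]\big)=\langle\eps_O,t_j\rangle=\bar t_j$$
for all $j\in J$. The classes $\bar t_j$ generate $A$, so $\omega\circ\delta$ is the identity.
\end{proof}

\end{document}
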